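\documentclass[10pt, a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\bS{\mathbf{S}}
\def\bZ{\mathbf{Z}}
\def\bU{\mathbf{U}(1)}
\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\fe{\mathfrak{e}}
\def\fl{\mathfrak{l}}
\def\fX{\mathfrak{X}}
\def\val{\mathrm{val}}
\def\tr{\mathrm{tr}\,}
\def\Gal{\mathrm{Gal}}
\def\ST{\mathrm{ST}}

\begin{document}

\title{$\ell$-modular representations of quasi-split $p$-adic groups: globalisation}
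\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split reductive group over a finite extension of $\QQ_p$. We construct a cocompact arithmetic lattice $\Gamma$ of $G$ such that, for every prime $\ell\neq p$, every irreducible smooth $\overline{\mathbb F}_\ell$-representation of $G$ is a subquotient of the space of functions on $\Gamma'\backslash G$ for a congruence subgroup $\Gamma'$. There is no condition on $p$, on $\ell$, on the type of $G$ or on the cuspidal support. In particular, every Satake parameter modulo $\ell$ is automorphic. The main step realises irreducible parabolically induced representations, with prescribed reduction modulo $\ell$, as local components of cusp forms.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Let $F$ be a finite extension of $\QQ_p$, and $G$ the group of $F$-points of a connected reductive group. Let $\ell\ne p$ be a prime and $k=\overline{\mathbb F}_\ell$. All representations of $G$ are smooth.

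The $k$-representations of $G$ were studied by Vign\'eras \cite{V} as the local counterpart of congruences between automorphic forms. Much of the theory consists of local exhaustion theorems. Maximal simple types give all the cuspidal $k$-representations of $\mathrm{GL}_n(F)$ by \cite{V}, and those of the Levi subgroups of $\mathrm{SL}_n(F)$ by the work of Cui \cite{Cui}. For any $G$, every irreducible $k$-representation occurs in the reduction of an $\ell$-adic one \cite{Dat}. Here we consider the global exhaustion problem: which irreducible $k$-representations are actually seen by automorphic forms?

For cuspidal representations the method is classical. Their coefficients are compactly supported modulo the centre, so they can be globalised by Poincar\'e series \cite{Hen,V}. This is the usual first step of a local-global argument modulo $\ell$; see for instance \cite{MS}. Discrete series can be globalised as well \cite{Clo}.

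The other representations lie in families of parabolic inductions $i_P(\sigma\chi)$, where $\chi$ is an unramified character, and the difficulty is to control $\chi$. Limit multiplicity theorems \cite{Shin} approximate a unitary $\chi$ in the archimedean topology, which says nothing about $\chi$ modulo $\ell$. For $\mathrm{GL}_n$ one can use automorphic induction \cite{AC}, or potential automorphy as in \cite[Appendix A]{EG}, and for classical groups one can appeal to the endoscopic classification. These tools are not available for a general group, and we know of no earlier result covering all cuspidal supports in that generality.

We solve the problem for all quasi-split groups. These include $\mathrm{SL}_n(F)$ and its Levi subgroups, as well as the quasi-split spin and exceptional groups.

\subsection{Main results}

From now on $G$ is quasi-split.

\begin{defn}
Let $\Gamma$ be a cocompact arithmetic lattice of $G$. An irreducible $k$-representation of $G$ is \textbf{automorphic for $\Gamma$} if it is a subquotient of $C^\infty(\Gamma'\backslash G,k)$ for some congruence subgroup $\Gamma'$ of $\Gamma$.
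\end{defn}

\begin{thm}[Global exhaustion]
\label{thmA}
There is a torsion-free cocompact arithmetic lattice $\Gamma$ of $G$ such that, for every $\ell\neq p$, every irreducible $\overline{\mathbb F}_\ell$-representation of $G$ is automorphic for $\Gamma$.
\end{thm}

Over $\CC$, only countably many representations occur in these spaces, and they are unitary. The theorem says that no constraint survives modulo $\ell$. In terms of Hecke operators we obtain the following.

\begin{cor}
\label{corA}
Let $\Gamma$ be the lattice constructed for Theorem \ref{thmA}, and $U$ a compact open subgroup of $G$.
\begin{enumerate}
\item If $U$ is hyperspecial, every ring homomorphism $\ZZ[U\backslash G/U]\to k$ is the system of eigenvalues of an eigenvector in $k[\Gamma'\backslash G/U]$, for some congruence subgroup $\Gamma'$.
\item If $U$ is pro-$p$, an element of $k[U\backslash G/U]$ is invertible if and only if it acts invertibly on $k[\Gamma'\backslash G/U]$ for every congruence subgroup $\Gamma'$.
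\end{enumerate}
\end{cor}

Both results rest on an exact globalisation in characteristic zero. We identify $\overline{\QQ}_\ell$ with $\CC$. A character is \textbf{weakly unramified} if it is trivial on the kernel of the Kottwitz homomorphism.

\begin{thm}[Globalisation of induced representations]
\label{thmB}
There are a totally real field $K$, a place $v$ with $K_v=F$, and a quasi-split $K$-group $\bG$ with $\bG(K_v)=G$, which have the following property. Let $\ell\ne p$, let $P$ be a parabolic subgroup of $G$ with Levi factor $M$, and let $\sigma$ be an irreducible $\ell$-integral supercuspidal representation of $M$. Then there is a weakly unramified character $\chi$ of $M$, with trivial reduction modulo $\ell$, such that:
\begin{itemize}
\item $i_P(\sigma\chi)$ is irreducible and tempered;
\item $i_P(\sigma\chi)$ is the component at $v$ of a cuspidal automorphic representation, in the discrete series at infinity, of an inner form of $\bG$ which is isomorphic to $\bG$ at all finite places.
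\end{itemize}
\end{thm}

We do not treat groups which are not quasi-split, or local fields of characteristic $p$. The proof uses endoscopic transfer and the standard fundamental lemma. It uses no Galois representations, no local Langlands correspondence for $G$, and no weighted fundamental lemma.

\subsection{The structure of this article}

The plan is to globalise $M$ as a twisted Levi subgroup attached to a CM extension of $K$, where twisting by $\chi$ is easy, and then to transfer cusp forms to $\bG$. Such a subgroup is not endoscopic in general. In Section \ref{sec2} we reach it by a chain of endoscopic groups and central extensions.

The main difficulty is cancellation. The groups in the chain need not be Levi subgroups at $v$. The local transfer therefore has signs, and automorphic representations about which we know nothing could cancel the one that we follow.

Section \ref{sec3} prepares three tools, each of them known in substance:
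\begin{itemize}
\item a Fourier inversion over inner forms at infinity, based on Shelstad's character identities \cite{She};
\item the compatibility of transfer with Jacquet modules, due to Hiraga and Xu \cite{Hir,Xu};
\item the bound for $p$-adic valuations of exponents which underlies Hida theory \cite{Hida}.
\end{itemize}

The new point is their combination in Section \ref{sec4}. We twist $\sigma$ by high powers of an algebraic Hecke character which is trivial modulo $\ell$ at $v$, so that its exponent becomes extremal $p$-adically. We show that \textbf{every} term of the stabilised trace formula which can reach this exponent is non-negative. Hence nothing cancels, and Theorem \ref{thmB} follows by induction.

In Section \ref{sec5} we move to a group which is compact at infinity. We first make a component above $\ell$ supercuspidal by a congruence, as in \cite{FS}, and then prove Theorem \ref{thmA} and Corollary \ref{corA}.

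\section{Global forms}
\label{sec2}

\subsection{Notation}

\begin{itemize}
\item[] $d=[F:\QQ_p]$, and $\varpi=$ a uniformiser of $F$;
\item[] $\val=$ the valuation of $\overline F$ with $\val(\varpi)=1$;
\item[] $i_P,r_P=$ the normalised induction and Jacquet functors;
\item[] $F'=$ a finite Galois extension of $\QQ_p$ which contains $F$ and splits $G$;
\item[] $\Delta=\Gal(F'/F)$.
\end{itemize}

We fix isomorphisms $\overline F\cong\CC\cong\overline{\QQ}_\ell$. A character $\chi$ is \textbf{integral} if its values lie in $\overline\ZZ_\ell^\times$, and we write $\chi\equiv1$ if moreover its reduction is trivial. Integrality always refers to $\ell$, and $\val$ always refers to $p$.

By Krasner's lemma there is a totally real Galois number field $E$ which is dense in $F'$. Put $K=E\cap F$. Then $\Gal(E/K)=\Delta$, and the inclusion $K\subset F$ defines a place $v$ with $K_v=F$. Let $L\subset F$ be a totally imaginary quadratic extension of $K$, and $w$ its place defined by the inclusion. We have $\Gal(EL/K)=\Delta\times\langle c\rangle$, where $c$ is complex conjugation.

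The words \textbf{split} and \textbf{inert}, for a finite place of $K$, refer to $L/K$. Thus $v$ is split. We write $\AA$ and $\AA_f$ for the ad\`eles and finite ad\`eles of $K$, and we take $\overline K\subset\overline F=\CC$.

The letter $\tau$ denotes an embedding $K\to\CC$, and $\tau_0$ is the inclusion. Let $\Sigma_v$ be the set of the $d$ embeddings which induce $v$. We extend each $\tau$ to $\overline K$, in such a way that $\tau_0$ remains the inclusion and each $\tau\in\Sigma_v$ induces $w$ on $L$.

A \textbf{datum} is a based root datum $\Psi=(X,I,X^\vee,I^\vee)$ with an action of $\Delta$. Let $W$ be its Weyl group and $w_0$ the longest element. Letting $c$ act by $-w_0$, we obtain a quasi-split $K$-group $\bG_\Psi$. It has a compact maximal torus at every real place. At a split place the Galois group acts through $\Delta$, and in particular $\bG_\Psi(K_v)$ is the quasi-split $F$-group defined by $\Psi$. The datum $\ZZ$, with no roots and trivial action, gives the norm one torus $\bU$ of $L/K$.

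\subsection{A chain of endoscopic groups}
\label{chain}

Consider a pair $(\Psi,\nu)$, where $\nu\in X$ is dominant and fixed by $\Delta$. It defines a standard parabolic subgroup $P$ of $\bG_\Psi(F)$, whose Levi factor $M$ has simple roots
$$I_\nu=\{\alpha\in I:\langle\nu,\alpha^\vee\rangle=0\}.$$
Every standard parabolic subgroup arises in this way. When $I_\nu\neq I$ we define two new data.

\medskip
\noindent\textbf{The datum $\tilde\Psi$.} Its lattice is $\tilde X=X\oplus\ZZ^I$. Its simple roots are the $(\alpha,0)$ and its simple coroots are the $(\alpha^\vee,e_\alpha^\vee)$, where $(e_\alpha)$ and $(e^\vee_\alpha)$ are the standard dual bases. The group $\bG_{\tilde\Psi}$ has simply connected derived group. It is a central extension of $\bG_\Psi$, and the kernel is a product of restrictions of scalars of $\bU$ from subfields of $E$. We regard $\nu$ as an element of $\tilde X$.

\medskip
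\noindent\textbf{The datum $\Psi'$.} Put $\nu'=\sum_{\alpha\in I\setminus I_\nu}e_\alpha$, and let $s=\nu'(-1)$ in the dual torus $\hat T=\tilde X\otimes\CC^\times$. The lattice of $\Psi'$ is $\tilde X$. Its positive roots are the positive roots $\alpha$ of $\tilde\Psi$ such that $\alpha^\vee(s)=1$. Then $\Psi'$ has fewer roots than $\Psi$. The pairs $(\Psi',\nu)$ and $(\tilde\Psi,\nu)$ have the same Levi factor, and $s$ is central in its dual group.

\medskip
The element $s$ is fixed by $\Delta$ and by inversion. So the action of $\Delta\times\langle c\rangle$ on $\hat T$ in which $c$ acts by inversion makes $\bG_{\Psi'}$ an elliptic endoscopic group of $\bG_{\tilde\Psi}$. Since the derived group of the latter is simply connected, this datum is realised by an $L$-embedding
$$\xi:{}^L\bG_{\Psi'}\to{}^L\bG_{\tilde\Psi},$$
by \cite[Proposition 1]{Lan}.

For each standard parabolic subgroup of $G$, choose a pair $(\Psi,\nu)$ defining it, and iterate $(\Psi,\nu)\mapsto(\Psi',\nu)$ until $I_\nu=I$. Fix the finitely many embeddings $\xi$ which occur.

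Let $S_0$ be a finite set of finite places containing $v$ and all places where $EL$ or one of the $\xi$ ramifies. By weak approximation there is a totally real quadratic extension $K'\subset F$ of $K$ with $K'\otimes_K K_u\cong L\otimes_K K_u$ for all $u\in S_0$. We replace $K,E,L$ by $K',EK',LK'$, and restrict the $\xi$. From now on:
\begin{equation}
\label{unram}
\begin{array}{c}
[K:\QQ]\text{ is even, every finite place is split or inert,}\\
\text{and $E$ and all the $\xi$ are unramified at the inert places.}
\end{array}
\end{equation}
These choices do not depend on $\ell$.

\begin{ex}
For $G=\mathrm{SL}_n(F)$, the global group is a special unitary group. Up to central tori, one step replaces it by a product of two unitary groups, which collect the odd and the even numbered blocks of $M$. For $G$ of type $E_8$ and $M$ of type $E_7$, the root systems of the chain are $E_8\supset E_7\times A_1\supset E_7$.
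\end{ex}

\subsection{Characters of tori}

\begin{lem}
\label{tori}
Let $\bS$ be the torus attached to a datum without roots.
\begin{enumerate}
\item Every automorphic character of $\bS(\AA)$ is unitary, and is integral at $v$.
\item There are $m\geq1$ and an automorphic character $\psi$ of $\bU(\AA)$, unramified at all finite places, such that $\psi_\tau(z)=z^m$ for all $\tau$, $\psi_v\equiv1$ and $\val\,\psi_v(\varpi)=-md$.
\item Let $\bZ\subset\bS$ be a subtorus, and $\zeta$ an automorphic character of $\bZ(\AA)$ which is unramified at the inert places. Let $\eta$ be an integral character of $\bS(F)$ extending $\zeta_v$. Then $\zeta$ extends to an automorphic character $\zeta'$ of $\bS(\AA)$, unramified at the inert places, such that $\zeta'_v\eta^{-1}$ is unramified and $\zeta'_v\eta^{-1}\equiv1$.
\end{enumerate}
\end{lem}

\begin{proof}
The groups $\bS(K_\infty)$ and $\bS(\AA)/\bS(K)$ are compact, so an automorphic character $\theta$ is unitary and $\theta_\infty$ is algebraic. Let $t\in\bS(F)$. By finiteness of the class number, some power $t^h$ is the product, in $\bS(\AA_f)$, of some $\gamma\in\bS(K)$ and an element of the maximal compact subgroup. Then $\theta_v(t)^h=\theta_\infty(\gamma)^{-1}$ up to a root of unity, and $\gamma$ is a unit outside $v$. This proves Part 1.

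For Part 2, let $m$ be a multiple of the number of roots of unity in $L$. Then there is an everywhere unramified $\psi$ with the given components at infinity. Apply the preceding formula with $t=\varpi$. Among the extended embeddings $\tau$, exactly $d$ induce $w$, and none induces the other place of $L$ above $v$. Hence $\val\,\psi_v(\varpi)=-md$. A power of $\psi$ satisfies $\psi_v\equiv1$.

For Part 3, let $C$ be the product of the maximal compact subgroups of $\bS(K_u)$ over the inert places $u$. An element of $\bS(K)\cap\bZ(\AA)C$ lies in $\bZ(K)$, as one sees at infinity. So $\zeta$ defines a character, trivial on $C$, of the compact image of $\bZ(\AA)C$ in $\bS(\AA)/\bS(K)$. Extend it to the whole group and divide $\eta$ by its component at $v$. The result extends from $\bS(F)/\bZ(F)$ to $(\bS/\bZ)(F)$, where this subgroup has finite index. We are reduced to the case $\bZ=1$.

The product of $C$ and the maximal compact subgroup of $\bS(F)$ embeds in $\bS(\AA)/\bS(K)$, so we may suppose that $\eta$ is unramified. Up to an unramified character $\equiv1$, it is then a product of characters $\eta_i\circ x_i$, where $x_i:\bS\to\bU$ is a morphism over $K$ and $\eta_i$ is unramified of finite order. It therefore suffices to find, for each prime power $r^e$, an automorphic character of $\bU(\AA)$ of finite order, unramified at $v$ and at the inert places, whose value at $\varpi$ has order divisible by $r^e$.

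Let $\gamma\in L^\times$ be the element attached above to $t=\varpi$, and let $u\ne v$ be split. The order of $\varpi$ in the ray class group of $\bU$ of conductor $u$ is a multiple of the order of $\gamma$ in the multiplicative group of the residue field, modulo the roots of unity of $L$. By Kummer theory there is $j$ such that $\gamma$ is not an $r^j$-th power in $L(\mu_{r^\infty})$. For every $e'$, Chebotarev's theorem gives infinitely many primes of degree one of $L(\mu_{r^{j+e'}})$ modulo which $\gamma$ is not an $r^j$-th power. They lie above split places, and the order of $\gamma$ modulo such a prime is divisible by $r^{e'}$. Taking $e'$ large finishes the proof.
\end{proof}

\section{The trace formula and Jacquet modules}
\label{sec3}

In this section $\bG$ is any quasi-split connected reductive $K$-group with a compact maximal torus $T_\tau$ at every real place. We fix a global Whittaker datum and use it to normalise all local transfer factors \cite[\S5.3]{KS}. Transfers of functions exist by \cite{Ngo,Wal}.

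\subsection{Averaging over inner forms}

A \textbf{weight} $\lambda=(\lambda_\tau)$ is the dominant infinitesimal character of a discrete series packet of $\bG(K_\infty)$. It determines the packet. Let $V_\lambda$ be the algebraic representation with highest weights $\lambda_\tau-\rho$. We call $\lambda$ \textbf{very regular} if $\langle\lambda_\tau,\alpha^\vee\rangle\geq2$ for all $\tau$ and all positive roots $\alpha$. In this case, an irreducible unitary representation of an inner form of $\bG(K_\infty)$ with infinitesimal character $\lambda$ is in the discrete series \cite{SR,VZ}.

Put $\fX=\prod_\tau H^1(\RR,T_{\tau,\mathrm{sc}})$. Its characters are the families $\kappa=(\kappa_\tau)$ of elements of order at most $2$ in $\hat T/Z(\hat G)$. By the Hasse principle for $\bG_{\mathrm{sc}}$, an element $x\in\fX$ defines a pure inner form $\bG_x$ with $\bG_x(\AA_f)=\bG(\AA_f)$. It also defines a discrete series representation $\pi_{\lambda,x}$ of $\bG_x(K_\infty)$, where $\pi_{\lambda,1}$ is the generic one. Every discrete series representation of weight $\lambda$ of any of these groups is obtained in this way.

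Let $\lambda$ be very regular. Denote by $\cA_{\lambda,x}$ the multiplicity space of $\pi_{\lambda,x}$ in the discrete spectrum of $\bG_x$. It is an admissible unitary representation of $\bG(\AA_f)$, and it consists of cusp forms \cite{Wall}. Define
$$\cT_{\lambda,\kappa}=\frac1{|\fX|}\sum_{x\in\fX}\kappa(x)\,\cA_{\lambda,x},\qquad \cS_\lambda^{\bG}=\cT_{\lambda,1}.$$
We identify such combinations with their traces. Note that $\cS^\bG_\lambda$ has \textbf{non-negative} coefficients.

Suppose that $\bG_{\mathrm{der}}$ is simply connected. We write each elliptic endoscopic datum as $\fe=(\bH,s_\fe,\xi_\fe)$, and use it to identify the maximal tori of $\bH$ and $\bG$ over $\overline K$. This identification is Galois equivariant up to $W$. At $\tau$, composition with $\xi_\fe$ adds to infinitesimal characters a fixed element $\mu_{\fe,\tau}$, which is orthogonal to the coroots of $\bH$. Let $\Lambda(\fe,\lambda,\kappa)$ be the set of weights $\lambda'$ of $\bH$ such that, for every $\tau$, some $y_\tau\in W$ satisfies
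\begin{equation}
\label{link}
\lambda'_\tau+\mu_{\fe,\tau}=y_\tau\lambda_\tau,\qquad s_\fe=y_\tau\kappa_\tau\ \text{ in }\hat T/Z(\hat G).
\end{equation}
These weights are very regular. The set is empty if $\bH(K_\infty)$ has no compact maximal torus.

\begin{prop}
\label{stab}
Suppose that $\bG_{\mathrm{der}}$ is simply connected. Let $f=\otimes f_u\in C_c^\infty(\bG(\AA_f))$. Assume that, at one place $u_0$, the function $f_{u_0}$ and its chosen transfers are supported on strongly $\bG$-regular elements. Then
$$\cT_{\lambda,\kappa}(f)=\sum_{\fe}\iota(\fe)\sum_{\lambda'\in\Lambda(\fe,\lambda,\kappa)}\cS^\bH_{\lambda'}(f^\bH),$$
with constants $\iota(\fe)>0$.
\end{prop}

\begin{proof}
Let $f_x$ be a pseudo-coefficient of $\pi_{\lambda,x}$. Since $K$ has at least two real places, the simple trace formula \cite[Theorem 7.1]{Ar88} applies to $f_xf$ on $\bG_x$. As $\lambda$ is regular, proper Levi subgroups do not contribute to the spectral side \cite[\S3]{Ar89}. As $\lambda$ is very regular, this side is $\cA_{\lambda,x}(f)$.

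By the condition at $u_0$, the geometric side has only strongly regular elliptic terms. Its stabilisation \cite[\S6.4]{KS} gives
\begin{equation}
\label{rawstab}
\cA_{\lambda,x}(f)=\sum_\fe\iota(\fe)\,\ST^\bH(f_x^\bH f^\bH),
\end{equation}
where $\ST^\bH$ is the stable sum over strongly regular elliptic classes. We have used that the product of the normalised local transfer factors for $\bG_x$ is the canonical ad\`elic factor \cite[Proposition 4.4.1]{Ka18}.

Let $h_{\lambda'}$ be a pseudo-coefficient of one member of the packet of $\bH(K_\infty)$ of weight $\lambda'$. By Shelstad's identities (\cite{She}, and \cite[\S5.6]{Ka16} for inner twists), we may take
$$f_x^\bH=\sum_{\lambda'}\kappa'(x)\,h_{\lambda'}.$$
Here $\lambda'$ runs over the weights satisfying the first equation of (\ref{link}), and $\kappa'_\tau=y_\tau^{-1}s_\fe$. No Kottwitz sign appears, because $\bG_x$ is quasi-split at all finite places. Multiplying (\ref{rawstab}) by $\kappa(x)$ and averaging, we obtain
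$$\cT_{\lambda,\kappa}(f)=\sum_\fe\iota(\fe)\sum_{\lambda'\in\Lambda(\fe,\lambda,\kappa)}\ST^\bH(h_{\lambda'}f^\bH).$$

When $\kappa=1$, only the principal datum, where $s_\fe$ is central, survives. Thus
\begin{equation}
\label{stable}
\cS^\bG_\lambda(f)=\ST^\bG(h_\lambda f).
\end{equation}
Equation (\ref{stable}) does not require $\bG_{\mathrm{der}}$ to be simply connected: in general one uses $z$-pairs for the other data, and their terms vanish in the same way. Applying it to each $\bH$ gives the result.
\end{proof}

\subsection{Local transfer}

Let $u$ be a finite place and $\fe=(\bH,s_\fe,\xi_\fe)$ as above.

Suppose first that $\bG$ is unramified at $u$. Choose a hyperspecial subgroup $U_u$ with respect to which the Whittaker datum is unramified, and let $e_{U_u}$ be its idempotent. We use the fundamental lemma in the following form.
\begin{itemize}
\item If $\fe$ is ramified at $u$, then $0$ is a transfer of $e_{U_u}$ \cite[Proposition 7.5]{Ko86}.
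\item If $\xi_\fe$ is unramified at $u$, the idempotent of any hyperspecial subgroup of $\bH(K_u)$ is a transfer of $e_{U_u}$ \cite{Ngo,Wal,Hal}.
\item If $\fe$ is unramified but $\xi_\fe$ is not, this idempotent has to be multiplied by a character of $\bH(K_u)$. Indeed, $\xi_\fe$ differs from an unramified embedding by a central cocycle.
\end{itemize}
In every case the transfer is an idempotent.

Now let $u$ be arbitrary, with uniformiser $\varpi_u$. Let $a$ be a dominant $K_u$-rational cocharacter of $\bG$, with parabolic subgroup $P$ and centraliser $M$. For $\varphi\in C_c^\infty(M)$, the trace Paley--Wiener theorem \cite{BDK} gives a function $r_a^*\varphi$ on $\bG(K_u)$ such that
$$\tr\pi(r^*_a\varphi)=\tr r_P(\pi)(\varphi)$$
for all admissible $\pi$.

Let $B_u(\fe,a)$ be the finite set of dominant $K_u$-rational cocharacters of $\bH$ of the form $b=ya$ with $y\in W$. The centraliser $H_b$ of $b$ is a Levi subgroup of $\bH(K_u)$. It is also an endoscopic group of $M$, with semisimple element $y^{-1}s_\fe$.

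\begin{lem}[Hiraga, Xu]
\label{jac}
Let $\varphi^b$ be a transfer of $\varphi$ to $H_b$.
\begin{enumerate}
\item The function $\sum_{b\in B_u(\fe,a)}r_b^*\varphi^b$ is a transfer of $r_a^*\varphi$.
\item Translating $\varphi$ by $a(\varpi_u)$ translates $\varphi^b$ by $b(\varpi_u)$ and multiplies it by a non-zero constant which does not depend on $\varphi$.
\item If $y^{-1}s_\fe$ is central in $\hat M$, then $H_b\cong M$, and one can take $\varphi^b=\omega_b\varphi$ for a character $\omega_b$ of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 is the dual form of the formula in \cite[\S5]{Hir} and \cite[Appendix C]{Xu}. We recall the argument. Let $\Theta$ be a stable virtual character of $\bH(K_u)$. Its transfer is a virtual character \cite{Ar96}. After normalisation by Weyl discriminants, the value of the transfer at $\gamma$ is $\sum\Delta_\fe(\gamma',\gamma)\Theta(\gamma')$, where $\Delta_\fe$ is the transfer factor and $\gamma'$ runs over the stable classes matching $\gamma$.

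Take $\gamma=a(\varpi_u)^nm$, with $m\in M$ and $n$ large. The isomorphism between the centralisers of $\gamma$ and $\gamma'$ sends $a$ to a conjugate of a unique $b\in B_u(\fe,a)$. The classes $\gamma'$ giving this $b$ are the stable classes of $H_b$ which match $\gamma$ in $M$. By \cite{Ca77}, the normalised characters at these elements are those of the Jacquet modules. The Whittaker normalised factors for $(\bG,\bH)$ and $(M,H_b)$ agree there. Hence the Jacquet module of the transfer of $\Theta$ is the sum over $b$ of the transfers of the Jacquet modules of $\Theta$. Stable virtual characters determine stable orbital integrals \cite{Ar96}, so Part 1 follows.

Part 2 is the central equivariance of transfer factors \cite[\S4.4]{LS}. In Part 3, the endoscopic datum of $M$ is the principal one. Its $L$-embedding differs from the identity by a cocycle with values in $Z(\hat M)$, and the normalised transfer factor is the corresponding character.
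\end{proof}

\begin{rem}
\label{translate}
Let $z$ be central in $M$. The trace of an admissible representation of $M$ on the translate of $\varphi$ by $z^n$ is a finite linear combination of sequences $e^n$, where $e$ runs over eigenvalues of $z$. So an identity between such traces which holds for all large $n$ holds for $n=0$, and it holds separately for each $e$.

This lets us remove the condition at $u_0$ in Proposition \ref{stab} when $f_{u_0}=r^*_a\varphi$ with $a$ regular. Indeed, after translation by a large power of $a(\varpi_{u_0})$, the support of $\varphi$ consists of strongly regular elements which contract the unipotent radical of $P$. By \cite{Ca77} and the Weyl integration formula, $r_a^*\varphi$ and the $r_b^*\varphi^b$ can then be chosen with strongly $\bG$-regular support.
\end{rem}

\subsection{A bound for exponents}

\begin{lem}
\label{slope}
Let $b$ be a dominant $F$-rational cocharacter of $\bG$, with parabolic subgroup $Q$. There is a constant $C$ with the following property. For every very regular $\lambda$, every irreducible $\Pi\subset\cA_{\lambda,x}$, and every eigenvalue $e$ of $b(\varpi)$ on $r_Q(\Pi_v)$, we have
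$$-\val(e)\leq\sum_{\tau\in\Sigma_v}\langle\lambda_\tau,b\rangle+C.$$
\end{lem}

\begin{proof}
Choose a neat level $U=U_vU^v$ with $\Pi^U\neq0$, where $U_v$ is small and has an Iwahori factorisation with respect to $Q$. By \cite[\S4.1]{Ca}, the operator $[U_vb(\varpi)U_v]$ has the eigenvalue $\delta_Q(b(\varpi))^{-1/2}e$ on $\Pi^U$. Since $\Pi$ comes from cusp forms in the discrete series at infinity, $\Pi^U$ occurs in the cohomology of the locally symmetric space of $\bG_x$ of level $U$, with coefficients in $V_\lambda^\vee$ \cite{Bo,BW}.

Regard $V_\lambda^\vee$ as a $p$-adic representation. The group $\bG(F)$ acts on its factors indexed by $\Sigma_v$. For $U_v$ small, there is a lattice which is stable under the components of $U$ above $p$ and is the sum of its weight spaces for $b$. For instance, one can use a Chevalley model over a splitting field.

The weights of $b$ on $V_\lambda^\vee$ are at least $-n$, where $n=\sum_{\tau\in\Sigma_v}\langle\lambda_\tau-\rho,b\rangle$. So $\varpi^nb(\varpi)$ preserves the lattice, and $\varpi^n[U_vb(\varpi)U_v]$ preserves the integral cohomology. The eigenvalues of this operator have non-negative valuation, which gives the bound.
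\end{proof}

\section{Ordinary families}
\label{sec4}

\subsection{Definition, and the cuspidal case}

Let $(\Psi,\nu)$ be one of the pairs of Section \ref{chain}, including those of the form $(\tilde\Psi,\nu)$. Put $\bG=\bG_\Psi$, and let $P$ and $M$ be as before. We consider triples $(\bZ,\zeta,\sigma)$, where:
\begin{itemize}
\item $\bZ$ is a central subtorus of $\bG$ on which $\nu$ is trivial;
\item $\zeta$ is an automorphic character of $\bZ(\AA)$, unramified at the inert places;
\item $\sigma$ is an irreducible supercuspidal representation of $M$, whose central character is integral and extends $\zeta_v$.
\end{itemize}

\begin{defn}
\label{family}
An \textbf{ordinary family} for $(\bZ,\zeta,\sigma)$ consists of a finite set $S\ni v$ of split places, of elements $\lambda_\tau\in X\otimes\QQ$, and of irreducible representations
$$\Pi_N\subset\cA_{\lambda+N\nu,\,x_N}$$
indexed by an infinite set of positive integers $N$, where $\lambda+N\nu=(\lambda_\tau+N\nu)_\tau$ is a very regular weight. We require:
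\begin{enumerate}
\item[(a)] $\bZ(\AA_f)$ acts on $\Pi_N$ by $\zeta$.
\item[(b)] For $u\notin S$, some hyperspecial subgroup fixes a non-zero vector of $\Pi_{N,u}$. For $u\in S\setminus\{v\}$, the Jacquet module of $\Pi_{N,u}$ along a Borel subgroup is non-zero.
\item[(c)] $\Pi_{N,v}\cong i_P(\sigma\chi_N)$, where $\chi_N$ is weakly unramified, $\chi_N\equiv1$, and $\sigma\chi_N$ is unitary.
\item[(d)] For every $F$-rational central cocharacter $b$ of $M$, the quantity
$$\val\,\chi_N(b(\varpi))+Nd\langle\nu,b\rangle$$
is bounded independently of $N$.
\end{enumerate}
\end{defn}

We may always add split places to $S$, and discard finitely many $N$. Since $\bZ(K)$ is dense in $\bZ(K_\infty)$, condition (a) implies that $\bZ(\AA)$ acts by $\zeta$ on the corresponding cusp forms.

\begin{lem}
\label{irred}
If $\sigma\chi_N$ is unitary and (d) holds, then $i_P(\sigma\chi_N)$ is irreducible for large $N$.
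\end{lem}

\begin{proof}
A non-trivial element of $N_{\bG(F)}(M)/M$ moves $P$, so it moves the restriction of $\nu$ to the split centre of $M$. By (d), it moves the central character of $\sigma\chi_N$ when $N$ is large. A unitary supercuspidal representation with trivial stabiliser induces irreducibly, by Bruhat's theorem \cite[Theorem 6.6.1]{Ca}.
\end{proof}

\begin{prop}
\label{base}
If $I_\nu=I$, every triple has an ordinary family.
\end{prop}

\begin{proof}
We use Poincar\'e series as in \cite[Appendice 1]{Hen}, with some care about ramification. Let $\bZ'$ be the connected centre of $\bG$. Apply Lemma \ref{tori} (3) to $\bZ\subset\bZ'$ and the central character of $\sigma$, and let $\zeta'$ be the result. The principal units of $\overline\ZZ_\ell$ form a divisible group. So there is an unramified character $\chi_0\equiv1$ of $M=\bG(F)$ such that $\bZ'(F)$ acts on $\sigma\chi_0$ by $\zeta'_v$. In particular $\sigma\chi_0$ is unitary.

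Let $S\ni v$ be a finite set of split places outside which $\bG$ and $\zeta'$ are unramified. Choose $f=\otimes f_u$ on $\bG(\AA)$, transforming by $\zeta'$ under $\bZ'(\AA)$ and with $f(1)\ne0$, as follows.
\begin{itemize}
\item At infinity, take a coefficient, finite under a maximal compact subgroup, of an integrable discrete series representation of very regular weight $\lambda$.
\item At $v$, take a coefficient of $\sigma\chi_0$.
\item At $u\in S\setminus\{v\}$, take a function with compact support modulo $\bZ'(K_u)$ which lies in the principal series part of the Bernstein decomposition of the space of such functions. This part is non-zero, since $\zeta'_u$ extends to a maximal torus of a Borel subgroup.
\item At $u\notin S$, take the right $U_u$-invariant function with support $\bZ'(K_u)U_u$ and value $1$ at $1$, where $U_u$ is hyperspecial.
\end{itemize}
The series
$$\Phi(g)=\sum_{\gamma\in\bZ'(K)\backslash\bG(K)}f(\gamma g)$$
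converges absolutely. It is a cusp form, because $\sigma$ is supercuspidal.

Fix two opposite Borel subgroups over $K$. At two further split places $u_1$ and $u_2$, replace $U_{u_1}$ and $U_{u_2}$ by the inverse images of the two unipotent radicals over the residue fields. These radicals meet trivially in $\bG/\bZ'$. So each term with $\gamma\notin\bZ'(K)$ in $\Phi(1)$ vanishes once $u_1$ and $u_2$ have large norm. By dominated convergence, we can choose them so that $\Phi(1)\neq0$. Add them to $S$.

Let $\Pi$ be the finite part of an irreducible constituent of the representation generated by $\Phi$. It satisfies (a), and $\Pi_v\cong\sigma\chi_0$. It satisfies (b), because a non-zero vector fixed by the pro-unipotent radical of an Iwahori subgroup has non-zero image in the Jacquet module.

Here $\nu$ is a morphism $\bG\to\bU$. With $\psi$ and $m$ as in Lemma \ref{tori} (2), the representations $\Pi_N=\Pi\otimes(\psi\circ\nu)^{N/m}$, for $N$ divisible by $m$, form an ordinary family.
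\end{proof}

\subsection{Central extensions}

\begin{prop}
\label{central}
If every triple for $(\tilde\Psi,\nu)$ has an ordinary family, then so does every triple for $(\Psi,\nu)$.
\end{prop}

\begin{proof}
Let $q:\tilde\bG\to\bG$ be the projection and $\bZ_1$ its kernel. At a split place $\bZ_1$ is an induced torus, so $q$ is surjective on points, and the same holds for Levi subgroups. At a place where $\tilde\bG$ is unramified, $q$ maps a hyperspecial subgroup onto a hyperspecial subgroup, by Lang's theorem.

Pull back $(\bZ,\zeta,\sigma)$ to a triple with torus $q^{-1}(\bZ)$, and let $(\tilde\Pi_N)$ be an ordinary family for it. Write $x=x_N$. The cusp forms belonging to $\tilde\Pi_N$ are invariant under $\bZ_1(\AA)$. The Hasse norm theorem gives the Hasse principle for $\bZ_1$, hence
$$\bG_x(K)\cap q(\tilde\bG_x(\AA))=q(\tilde\bG_x(K)).$$
The subgroup $q(\tilde\bG_x(\AA))$ is open and normal, and contains the ad\`elic points of all unipotent radicals. So these forms extend by zero to cusp forms on $\bG_x(K)\backslash\bG_x(\AA)$.

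Projecting to a suitable irreducible summand, we find a cuspidal representation of $\bG_x(\AA)$ whose pull-back contains the given one. It is in the discrete series at infinity, with the same weight. Its finite part $\Pi_N$ satisfies (a) and (b) by the first paragraph.

The character $\chi_N$ is trivial on $\bZ_1(F)$, so it descends to $M$. It remains weakly unramified, because an extension by an induced torus is surjective on the kernels of the Kottwitz homomorphisms \cite[\S7]{Ko97}. This gives (c). Finally (d) holds because a multiple of each central cocharacter of $M$ lifts.
\end{proof}

\subsection{Positivity of the ordinary transfer}

The next proposition is the key step.

\begin{prop}
\label{key}
If every triple for $(\Psi',\nu)$ has an ordinary family, then so does every triple for $(\tilde\Psi,\nu)$.
\end{prop}

\begin{proof}
Write $\bG=\bG_{\tilde\Psi}$ and $\bH_0=\bG_{\Psi'}$. Let $\fe_0=(\bH_0,s,\xi)$ be the datum of Section \ref{chain}, and $M$ the common Levi factor at $v$. Let $a$ be the sum of the positive coroots of $\bG$ which are not coroots of $M$. It is dominant and fixed by $\Delta$, and its centraliser is $M$. For $y\in W$ we have
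\begin{equation}
\label{convex}
\langle y\nu,a\rangle\le\langle\nu,a\rangle,\quad\text{with equality only if }y\in W_M.
\end{equation}
Indeed, $\nu-y\nu$ is a non-negative combination of simple roots. In the case of equality only roots of $M$ occur in it, so it is orthogonal to $\nu$ for an invariant inner product. Since $y\nu$ and $\nu$ have the same length, they are equal, and $y\in W_M$.

Let $(\bZ,\zeta,\sigma)$ be a triple for $\bG$.

\medskip
\noindent\textbf{Step 1: the family on $\bH_0$.} We have $a\in B_v(\fe_0,a)$. Let $\omega$ be the character of $M$ attached to $b=a$ in Lemma \ref{jac} (3). We show that $\omega$ is unitary and integral.

On the Weil group of $EL$, the embedding $\xi$ is given by a homomorphism to $Z(\hat H_0)$, on which $c$ acts by inversion. Each coordinate of this homomorphism is a Hecke character $\beta$ of $EL$ with $\beta\circ c=\beta^{-1}$. Thus $\beta(t)^2=\beta(t/c(t))$. By Lemma \ref{tori} (1), applied to the norm one torus of $EL/E$, the character $\beta$ is unitary, and integral above $v$. The restriction of the parameter of $\omega$ to the Weil group of $F'$ is given by these characters. So $\omega$ is unitary and integral on the norms from $F'$ in the maximally split maximal torus of $M$, and hence on $M$.

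By the central equivariance of transfer factors, the transfer from $\bH_0$ to $\bG$ multiplies central characters on $\bZ$ by an automorphic character $\omega_\bZ$ \cite[\S4.4, \S6.4]{LS}. Its component at $v$ is the restriction of $\omega$. It is unramified at the inert places by (\ref{unram}). Therefore $(\bZ,\zeta\omega_\bZ^{-1},\sigma\omega^{-1})$ is a triple for $\bH_0$. Let $(\Pi^0_N)$ be an ordinary family for it, with weights $\lambda^0+N\nu$, characters $\chi_N$ and set of places $S$. Enlarge $S$ so that $\xi$ is unramified outside $S$ and $S$ contains a place $u_0\neq v$.

Put $\lambda_\tau=\lambda^0_\tau+\mu_{\fe_0,\tau}$ and $\kappa_\tau=s$. For large $N$, the weight $\lambda+N\nu$ of $\bG$ is dominant and very regular. For the simple roots of $M$ this follows from the same property for $\bH_0$, and for the others from $\langle\nu,\alpha^\vee\rangle>0$. By (\ref{link}) with $y_\tau=1$, we have
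$$\lambda^0+N\nu\in\Lambda(\fe_0,\lambda+N\nu,\kappa).$$

\noindent\textbf{Step 2: an identity of Jacquet modules.} Put $a_v=a$. For $u\in S\setminus\{v\}$, let $a_u$ be the sum of all positive coroots, whose centraliser is a torus. Let $M_S$ be the product of the centralisers of the $a_u$ for $u\in S$. For an admissible representation $A$ of $\bG(\AA_f)$, let $J(A)$ be the Jacquet module, along $(a_u)_{u\in S}$, of the vectors fixed by $\prod_{u\notin S}U_u$. It is an admissible representation of $M_S$ with an action of $\bZ(\AA_f)$.

Let $\varphi=\otimes\varphi_u\in C_c^\infty(M_S)$. Apply Proposition \ref{stab} to
$$f=\bigotimes_{u\in S}r^*_{a_u}\varphi_u\otimes\bigotimes_{u\notin S}e_{U_u}.$$
By the fundamental lemma, Lemma \ref{jac} and Remark \ref{translate}, we obtain for all $\varphi$
\begin{equation}
\label{main}
\tr J(\cT_{\lambda+N\nu,\kappa})(\varphi)=\sum_{\fe}\iota(\fe)\sum_{\lambda'}\sum_{b}\tr J_b(\cS^\bH_{\lambda'})(\varphi^b).
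\end{equation}
Here $\fe$ runs over the elliptic data which are unramified outside $S$. They form a finite set, independent of $N$. The weight $\lambda'$ runs over $\Lambda(\fe,\lambda+N\nu,\kappa)$, and $b=(b_u)$ over $\prod_{u\in S}B_u(\fe,a_u)$. The functor $J_b$ takes the image of the idempotents given by the fundamental lemma, and then the Jacquet module along $b$. For $\fe_0$ we use hyperspecial subgroups which fix a non-zero vector of $\Pi^0_N$.

Let $e_N$ be the scalar by which $a(\varpi)$ acts on $\sigma\chi_N$. By (d),
\begin{equation}
\label{eN}
-\val(e_N)=Nd\langle\nu,a\rangle+O(1),
\end{equation}
where $O(1)$ denotes a quantity bounded independently of $N$. We may translate $\varphi$ by powers of $a(\varpi)$, and $f$ by elements of $\bZ(\AA_f)$. By linear independence of characters, (\ref{main}) remains true if we keep on each side only the part which transforms by $e_N$ and by $\zeta$. We do so.

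\medskip
\noindent\textbf{Step 3: the terms which remain.} Suppose that the term $(\fe,\lambda',b)$ has a non-zero such part, and write $b_v=ya$. We claim that, for large $N$, the element $y^{-1}s_\fe$ is central in $\hat M$.

By Lemma \ref{jac} (2), the element $b_v(\varpi)$ has an eigenvalue of valuation $\val(e_N)+O(1)$ on the Jacquet module of some constituent of $\cS^\bH_{\lambda'}$. Lemma \ref{slope} for $\bH$ and Equation (\ref{eN}) give
\begin{equation}
\label{ineq}
Nd\langle\nu,a\rangle\le\sum_{\tau\in\Sigma_v}\langle\lambda'_\tau,b_v\rangle+O(1).
\end{equation}

Let $\tau\in\Sigma_v$. By (\ref{link}), $\lambda'_\tau$ is within bounded distance of $Ny_\tau\nu$. Transported by $\tau$, the cocharacter $b_v$ is still a $W$-conjugate of $a$, because $\tau$ induces $w$ and $\Delta$ fixes $a$. By (\ref{convex}), each of the $d$ terms on the right of (\ref{ineq}) is therefore at most $N\langle\nu,a\rangle+O(1)$.

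For $\tau_0$ no transport is needed, and the term is
$$N\langle y^{-1}y_{\tau_0}\nu,a\rangle+O(1).$$
So for large $N$, the inequality (\ref{ineq}) forces equality in (\ref{convex}) for $y^{-1}y_{\tau_0}$. Thus $y^{-1}y_{\tau_0}\in W_M$. Now the second equation of (\ref{link}) gives
$$y^{-1}s_\fe=y^{-1}y_{\tau_0}s=s\quad\text{in }\hat T/Z(\hat G).$$
Since $s$ is central in $\hat M$, the claim follows.

\medskip
\noindent\textbf{Step 4: conclusion.} By Step 3, Lemma \ref{jac} (3) applies at $v$ to every remaining term. It also applies at the other places of $S$, where the Levi factor is a torus. Hence each remaining term on the right of (\ref{main}) is the trace of $\varphi$ on a character twist of a part of $J_b(\cS^\bH_{\lambda'})$. It is therefore a \textbf{non-negative} combination of irreducible characters of $M_S$.

Consider the term with $\fe=\fe_0$, $\lambda'=\lambda^0+N\nu$ and $b=(a_u)$. This $b$ is allowed: the places of $S$ are split, so there the Galois group acts on the tori of $\bH_0$ and $\bG$ in the same way. By (a), (b) and (c) for $\Pi^0_N$, this term contains an irreducible representation of $M_S$ whose component at $v$ is
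$$\sigma\omega^{-1}\chi_N\cdot\omega=\sigma\chi_N.$$

Nothing can cancel it, so it occurs on the left of (\ref{main}). Thus some $\cA_{\lambda+N\nu,x}$ contains an irreducible $\Pi_N$ which satisfies (a) and (b), and for which $\sigma\chi_N$ is a subquotient of $r_P(\Pi_{N,v})$. Then $\Pi_{N,v}$ is a subquotient of $i_P(\sigma\chi_N)$. Since $\omega$ is unitary, so is $\sigma\chi_N$, and (d) is unchanged. By Lemma \ref{irred}, $\Pi_{N,v}\cong i_P(\sigma\chi_N)$ for large $N$. This gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $P$ is standard. Let $(\Psi,\nu)$ be the pair chosen for it in Section \ref{chain}, and $\bG=\bG_\Psi$. Proposition \ref{base} applies to the last pair of the chain. By Propositions \ref{key} and \ref{central} and induction, every triple for $(\Psi,\nu)$ has an ordinary family. Any member of a family for $(1,1,\sigma)$ has the required properties.
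\end{proof}

\section{Compact quotients}
\label{sec5}

\subsection{The lattice}

Let $\bG$ be as in Theorem \ref{thmB}. There is an inner form $\bG^c$ of $\bG$ which is compact at all real places and isomorphic to $\bG$ at all finite places. Indeed, by \cite[Proposition 2.6]{Ko86} the obstruction is the sum of the local invariants in the Galois coinvariants of $\pi_1(\bG_{\mathrm{ad}})$. This group is killed by $2$, since $c$ acts by $-1$. The compact forms all have the same invariant, and $[K:\QQ]$ is even.

Fix a neat compact open subgroup $U_0^v$ of $\bG^c(\AA_f^v)$, and put
$$\Gamma=\bG^c(K)\cap U^v_0.$$
This is a torsion-free cocompact lattice of $G$, independent of $\ell$. Its congruence subgroups are its intersections with the compact open subgroups of $\bG^c(\AA_f^v)$.

\subsection{Transfer modulo $\ell$ to the compact form}

The representations of Section \ref{sec4} are constructed by endoscopy, and they need not occur for $\bG^c$. We avoid this obstruction by a congruence.

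Let $U_v$ be any compact open subgroup of $G$, and $\cH=\ZZ[U_v\backslash G/U_v]$. The \textbf{reduction} of a finite dimensional $\overline\QQ_\ell\otimes\cH$-module with a stable lattice is the semisimplification of the reduction of that lattice.

\begin{prop}
\label{definite}
Let $\lambda$ be very regular, and $\Pi\subset\cA_{\lambda,x}$ irreducible. Let $\mathfrak m$ be a simple $k\otimes\cH$-module which occurs in the reduction of $\Pi_v^{U_v}$. Then $\mathfrak m$ is a subquotient of $k[\Gamma'\backslash G/U_v]$ for some congruence subgroup $\Gamma'$.
\end{prop}

\begin{proof}
Fix a place $\fl$ above $\ell$, and a place $u_0\ne v,\fl$ where $\Pi$ is unramified.

\medskip
\noindent\textbf{Step 1: an anisotropic form.} Twist $\bG^c$ by the elements $x'\in H^1(\RR,T_{\tau_0,\mathrm{sc}})$. The groups $\bG^c_{x'}$ remain compact at the other real places, so they are anisotropic. Define the multiplicity spaces $\cA^c_{x'}$ of their discrete series of weight $\lambda$ as before, and let $\cS^c$ be their average.

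The computation in Proposition \ref{stab} applies to these groups. The spectral transfer factors at $\tau_0$ depend on $x'$ through the character $\kappa'_{\tau_0}$, so averaging kills every datum except the principal one. If $f_{u_0}$ has strongly regular support, Equation (\ref{stable}) gives
\begin{equation}
\label{Sc}
\cS^c(f)=\pm\ST^\bG(h_\lambda f)=\pm\cS_\lambda^\bG(f).
\end{equation}
By Remark \ref{translate}, $\cS^c$ and $\pm\cS^\bG_\lambda$ agree after taking the Jacquet module along a Borel subgroup at $u_0$. Both $\cS^c$ and $\cS^\bG_\lambda$ have non-negative coefficients. So some $\cA^c_{x'}$ contains an irreducible $\Pi^1$ with $\Pi^1_v\cong\Pi_v$, such that the Jacquet module of $\Pi^1_{u_0}$ contains an unramified character. Then $\Pi^1_{u_0}$ has a non-zero Iwahori fixed vector.

\medskip
\noindent\textbf{Step 2: a congruence.} Choose a neat level $U=\prod U_u$ with $(\Pi^1)^U\neq0$, with the given $U_v$, with $U_{u_0}$ an Iwahori subgroup, and with $U_\fl$ pro-$\ell$. Let $Y$ be the compact locally symmetric space of $\bG^c_{x'}$ of level $U$. Let $\varrho$ be an irreducible smooth representation of $U_\fl$.

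Since $\lambda$ is very regular, $H^*(Y,V_\lambda^\vee\otimes\varrho^\vee)$ is concentrated in the middle degree \cite{BW,VZ}. It is accounted for by the automorphic representations which are in the discrete series of weight $\lambda$ at infinity and contain $\varrho$. Let $n(\varrho)$ be the multiplicity of $\mathfrak m$ in its reduction. Then $n(1)>0$.

Up to a fixed sign, $n(\varrho)$ is the multiplicity of $\mathfrak m$ in the Euler characteristic of the cohomology with coefficients reduced modulo $\ell$. Since $U_\fl$ is pro-$\ell$, the reduction of $\varrho$ is a successive extension of trivial representations. Hence
$$n(\varrho)=\dim(\varrho)\,n(1)>0.$$

By \cite[Theorem 2 and its proof]{BP}, there is a non-zero cusp form $h\in C_c^\infty(\bG(K_\fl))$ with support in $U_\fl$. Choose $\varrho$ with $\varrho(h)\neq0$. We obtain a constituent $\Pi^2$ of $\cS^c$ such that:
\begin{itemize}
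\item $\Pi^2_\fl(h)\neq0$;
\item $\Pi^2_u$ has a non-zero $U_u$-fixed vector for all $u\ne\fl$;
\item $\mathfrak m$ occurs in the reduction of $(\Pi_v^2)^{U_v}$.
\end{itemize}

\noindent\textbf{Step 3: the compact form.} Put $f_\fl=h^**h$. Its trace is non-negative on unitary representations, and positive on $\Pi^2_\fl$. It is a cusp form, so its regular non-elliptic orbital integrals vanish. By \cite[Proposition 3.5]{Ar96}, there is a function $f_\fl^{\mathrm{st}}$ with the same stable orbital integrals, whose transfer to every non-principal endoscopic datum is zero.

For a test function with this component, only the principal datum contributes to the stabilised trace formula of $\bG^c$. Together with (\ref{Sc}), this gives
$$\cA^c_1(f_\fl^{\mathrm{st}}f^\fl)=\pm\cS^c(f_\fl f^\fl)$$
whenever $f_{u_0}$ has strongly regular support. By Remark \ref{translate}, we may also take $f_{u_0}=r_a^*\varphi$, where $a$ is regular and $\varphi$ is the idempotent of the maximal compact subgroup of the torus. Take $f_u=e_{U_u}$ for $u\neq v,\fl,u_0$.

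As a function of $f_v$, the right side is then, up to sign, a non-negative combination of irreducible characters which contains $\Pi^2_v$. Hence $\Pi^2_v$ occurs in $(\cA_1^c)^{U_1^v}$ for some compact open subgroup $U_1^v$ of $\bG^c(\AA_f^v)$.

Shrink $U_1^v$ so that it is neat and acts trivially on the reduction of an $\ell$-adic lattice in $V_\lambda^\vee$. Let $g_i$ represent $\bG^c(K)\backslash\bG^c(\AA_f^v)/U_1^v$, and put $\Gamma_i=\bG^c(K)\cap g_iU_1^vg_i^{-1}$. The space $(\cA_1^c)^{U_vU_1^v}$ is a space of algebraic modular forms with values in $V_\lambda^\vee$. It has a stable lattice whose reduction is
$$\bigoplus_ik[\Gamma_i\backslash G/U_v]^{\oplus\dim V_\lambda}.$$
So $\mathfrak m$ is a subquotient of some $k[\Gamma_i\backslash G/U_v]$. We take $\Gamma'=\Gamma\cap\Gamma_i$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\pi$ be an irreducible $k$-representation of $G$. It occurs in the reduction of an irreducible integral $\overline\QQ_\ell$-representation (\cite[Lemma 6.8]{Dat}; see also \cite{DHKM2}). The supercuspidal support $(M,\sigma)$ of the latter is integral \cite[Corollary 1.6]{DHKM}. So $\pi$ occurs in the reduction of $i_P(\sigma)$.

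An ordinary family for $(1,1,\sigma)$ gives a representation $\Pi$ of very regular weight with $\Pi_v\cong i_P(\sigma\chi)$ and $\chi\equiv1$. Reduction commutes with parabolic induction, so $\pi$ occurs in the reduction of $\Pi_v$.

Choose a pro-$p$ subgroup $U_v$ with $\pi^{U_v}\ne0$. The functor of $U_v$-invariants is exact, and gives a bijection between the irreducible representations which it does not kill and the simple $k\otimes\cH$-modules \cite[\S I.6]{V}. By Proposition \ref{definite}, $\pi^{U_v}$ is a subquotient of $C^\infty(\Gamma'\backslash G,k)^{U_v}$ for some $\Gamma'$. Hence $\pi$ is a subquotient of $C^\infty(\Gamma'\backslash G,k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
For Part 1, the Satake isomorphism shows that the given homomorphism is the reduction of the eigensystem of $i_B(\sigma)^U$, where $B$ is a Borel subgroup and $\sigma$ is an integral unramified character. A weakly unramified character of an unramified torus is unramified. So a member $\Pi$ of an ordinary family for $\sigma$ has $\Pi_v^U\neq0$, with the same reduction. By Proposition \ref{definite}, the homomorphism occurs as a subquotient of some $k[\Gamma'\backslash G/U]$. The Hecke algebra is commutative, so it also occurs on an eigenvector.

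For Part 2, suppose that $f$ acts invertibly on every $k[\Gamma'\backslash G/U]$. These spaces have finite dimension, so by Theorem \ref{thmA}, $f$ acts invertibly on every simple $k[U\backslash G/U]$-module. It therefore lies in no maximal left ideal, and has a left inverse $g$. The same argument gives a left inverse of $g$, so $f$ is invertible. The converse is clear.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar88} J. Arthur, \emph{The invariant trace formula II. Global theory}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Ar89} J. Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent. Math. 97 (1989).

\bibitem{Ar96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).

\bibitem{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120 (1989).

\bibitem{BDK} J. Bernstein, P. Deligne, D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).

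\bibitem{BP} R. Beuzart-Plessis, \emph{A short proof of the existence of supercuspidal representations for all reductive $p$-adic groups}, arXiv:1504.06157.

\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14 (1981).

\bibitem{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc. (2000).

\bibitem{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes (1995).

\bibitem{Ca77} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem{Clo} L. Clozel, \emph{On limit multiplicities of discrete series representations in spaces of automorphic forms}, Invent. Math. 83 (1986).

\bibitem{Cui} P. Cui, \emph{$\ell$-modular representations of $p$-adic groups $\mathrm{SL}_n(F)$: maximal simple $k$-types}, arXiv:2012.07492.

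\bibitem{Dat} J.-F. Dat, \emph{$\nu$-tempered representations of $p$-adic groups I: $\ell$-adic case}, Duke Math. J. 126 (2005).

\bibitem{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem{DHKM2} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Local Langlands in families: the banal case}, arXiv:2406.09283.

\bibitem{EG} M. Emerton, T. Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).

\bibitem{FS} J. Fintzen, S. W. Shin, \emph{Congruences of algebraic automorphic forms and supercuspidal representations}, Camb. J. Math. 9 (2021).

\bibitem{Hal} T. Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).

\bibitem{Hen} G. Henniart, \emph{La conjecture de Langlands locale pour $\mathrm{GL}(3)$}, M\'em. Soc. Math. France 11--12 (1984).

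\bibitem{Hida} H. Hida, \emph{Control theorems of $p$-nearly ordinary cohomology groups for $\mathrm{SL}(n)$}, Bull. Soc. Math. France 123 (1995).

\bibitem{Hir} K. Hiraga, \emph{On functoriality of Zelevinski involutions}, Compos. Math. 140 (2004).

\bibitem{Ka16} T. Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. 184 (2016).

\bibitem{Ka18} T. Kaletha, \emph{Global rigid inner forms and multiplicities of discrete automorphic representations}, Invent. Math. 213 (2018).

\bibitem{Ko86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem{Ko97} R. Kottwitz, \emph{Isocrystals with additional structure II}, Compos. Math. 109 (1997).

\bibitem{KS} R. Kottwitz, D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

\bibitem{Lan} R. Langlands, \emph{Stable conjugacy: definitions and lemmas}, Canad. J. Math. 31 (1979).

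\bibitem{LS} R. Langlands, D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).

\bibitem{MS} A. M\'inguez, V. S\'echerre, \emph{Local transfer for quasi-split classical groups and congruences mod $\ell$}, arXiv:2302.04532.

\bibitem{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem{SR} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).

\bibitem{She} D. Shelstad, \emph{Tempered endoscopy for real groups III: inversion of transfer and $L$-packet structure}, Represent. Theory 12 (2008).

\bibitem{Shin} S. W. Shin, \emph{Automorphic Plancherel density theorem}, Israel J. Math. 192 (2012).

\bibitem{V} M.-F. Vign\'eras, \emph{Repr\'esentations $\ell$-modulaires d'un groupe r\'eductif $p$-adique avec $\ell\neq p$}, Progr. Math. 137 (1996).

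\bibitem{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984).

\bibitem{Wal} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compos. Math. 105 (1997); \emph{Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{Wall} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman (1984).

\bibitem{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\mathrm{Sp}(N)$ and $\mathrm{SO}(N)$}, Manuscripta Math. 154 (2017).

\end{thebibliography}

\end{document}
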